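\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
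\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\begin{center}
\textbf{THE McKAY CORRESPONDENCE FOR SYMPLECTIC QUOTIENTS\\
AND THE FAMILIES OF COMPLEX REFLECTION GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
ABSTRACT. Let $\Gamma$ be a finite group of symplectic transformations of a complex vector space $U$. We prove that every projective crepant partial resolution of $U/\Gamma$, singular or not, is the main component of a moduli space of modules over $\C[U]\rtimes\Gamma$. It is homeomorphic to a Calogero--Moser space, with the same formal singularities, and it carries a Cohen--Macaulay sheaf of algebras which is derived equivalent to $\C[U]\rtimes\Gamma$. To every cyclotomic Hecke algebra of a complex reflection group, this attaches a variety whose torus-fixed points are the Calogero--Moser families. The proofs use no classification.

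\section*{Introduction}

A cyclotomic Hecke algebra of a complex reflection group $W\subset\mathrm{GL}(V)$ divides the irreducible characters of $W$ into families, its Rouquier blocks. Each character has a Schur element, with a valuation $a$ and a degree $A$. Chlouveraki \cite{Ch} completed the proof that $a$ and $A$ are constant on the families, by treating the exceptional groups with a computer. Her argument shows that the two functions are piecewise linear in the parameters. They behave like the weights of a line bundle at the fixed points of a torus, and one would like to know the variety on which this happens.

For the groups $G(\ell,1,n)$, the variety is known. The quotient $(V\oplus V^*)/W$ is resolved by quiver varieties, and a hyperk\"ahler rotation turns these into the Calogero--Moser spaces of Etingof and Ginzburg \cite{EG}. Gordon \cite{Go2} interpreted the $a$-function by means of their fixed points, and Gordon and Martino \cite{GM} related these points to the families. The resolutions also satisfy the McKay correspondence: their derived categories are equivalent to that of $\C[V\oplus V^*]\rtimes W$. This is due to Haiman \cite{Ha} and Bridgeland, King and Reid \cite{BKR} for the symmetric groups, and to Bezrukavnikov and Kaledin \cite{BeKa} for all symplectic resolutions of quotient singularities.

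Among irreducible complex reflection groups, only the symmetric groups, the groups $G(\ell,1,n)$ and $G_4$ admit such a resolution \cite{GK,Go1,Be}. For the others, including the Weyl groups of types $D$, $E$ and $F$, there are only singular minimal models, the $\Q$-factorial terminalizations. They exist by \cite{BCHM}, and their deformations are governed by Calogero--Moser spaces \cite{GK,Na}. Losev \cite{Lo} constructed reflexive ``Procesi sheaves'' on them, but the Cohen--Macaulay property, the vanishing of all higher cohomology and the derived equivalence remained conjectural. A description of all minimal models as moduli spaces was known for special groups, notably the wreath products \cite{BC}. It is the symplectic form of a question of Craw and Ishii \cite{CI}.

In this paper we obtain the moduli description and the McKay correspondence for \emph{every} finite symplectic group and \emph{every} projective crepant partial resolution (Theorem \ref{main}). For a complex reflection group, this gives the variety asked for above (Theorem \ref{families}). Its fixed points are the Calogero--Moser families, and the weights of its polarization give two functions whose sum is $a+A$. We do not prove that these two functions are $a$ and $A$ separately.

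The method is to rotate modules. In section 3, a trace identity turns polystable modules over $\C[U]\rtimes\Gamma$ into semisimple modules over a symplectic reflection algebra, and conversely. This idea is not ours. It goes back to Kronheimer \cite{Kr} in dimension two, the identity is a finite-dimensional form of Verbitsky's theorem on hyperholomorphic bundles \cite{Ve}, and Griffeth \cite{Gr} has used quaternionic rotation of Cherednik algebras to reprove the $n!$ theorem. In section 4 we show that the rotation preserves all extensions, in the manner of \cite{DGMS} and of Simpson's isosingularity theorem \cite{Si}. The singular points of the moduli space are then controlled by an algebra whose homological properties are known. This allows us, in section 5, to carry the final argument of \cite{BKR} over to singular varieties. Sections 1 and 2 contain the preliminaries.

\section{Generalities on moduli of modules}

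Let $\Gamma$ be a finite group and $U$ a finite-dimensional $\Gamma$-module, with an invariant Hermitian form and an orthonormal basis $(e_i)$. Let $B$ be a quotient of $T(U)\rtimes\Gamma$. We denote by $M_0$ the regular representation, with its usual Hermitian form, and by $G$ the group $\mathrm{Aut}_\Gamma(M_0)$. A $B$-module structure on $M_0$ extending the action of $\Gamma$ is an equivariant linear map $\xi:U\to\End(M_0)$ satisfying the relations of $B$. These structures form an affine $G$-scheme $\Rep(B)$. We set
$$\xi_i:=\xi(e_i),\qquad \mu(\xi):=\sum_i[\xi_i,\xi_i^*].$$

Let $\theta$ be an additive $\Z$-valued function on $\Gamma$-modules with $\theta(M_0)=0$. Let $\gamma_\theta$ be the central element of $\C\Gamma$ whose trace on each $\Gamma$-module $N$ is $\theta(N)$. A finite-dimensional $B$-module $N$ is \emph{semistable} if $\theta(N)=0$ and $\theta(N')\geq0$ for all submodules $N'$. The semistable modules form an abelian subcategory, closed under extensions. Its simple objects are called \emph{stable} and its semisimple objects \emph{polystable}. For $\theta=0$, these words mean simple and semisimple.

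The following theorem is due to King \cite{Ki}; for the topology in (3), see \cite{Ho}.

\begin{theorem}\label{king}\
\begin{enumerate}
\item The semistable locus of $\Rep(B)$ has a good quotient $\pi:\Rep(B)^{ss}\to\cM_\theta(B)$, which is projective over the affine scheme $\cM_0(B)$. Its closed points correspond to the closed orbits, which are those of the polystable modules. Over the open set $\cM^s_\theta(B)$ of stable modules, $\pi$ is a principal $G/\C^\times$-bundle.
\item There is an ample $\Q$-line bundle $\cL_\theta$ on $\cM_\theta(B)$ whose pull-back by a family $\mathcal T$ of semistable modules is $\bigotimes_{\chi\in\Irr(\Gamma)}(\det\Hom_\Gamma(\chi,\mathcal T))^{\theta(\chi)}$.
\item The solutions of $\mu(\xi)=\gamma_\theta$ in $\Rep(B)$ are polystable. Their quotient by the unitary subgroup of $G$ is homeomorphic, through $\pi$, to $\cM_\theta(B)$ with its classical topology.
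\end{enumerate}
\end{theorem}

We consider the coherent sheaf of algebras $\cE:=(\pi_*\cO\otimes\End(M_0))^G$ on $\cM_\theta(B)$. The action of $B$ on $M_0$ gives a \emph{tautological homomorphism} $B\to H^0(\cE)$.

\begin{lemma}\label{completion}
Let $y$ be a closed point of $\cM_\theta(B)$ and $O$ the closed orbit above it. Let $O_k$ be the subscheme defined by the $k$-th power of the ideal of $O$. Then
$$\widehat\cO_y=\varprojlim\C[O_k]^G,\qquad \widehat\cE_y=\varprojlim(\C[O_k]\otimes\End(M_0))^G.$$
The simple $\widehat\cE_y$-modules are the stable summands of the polystable module attached to $y$. The set $\cM_\theta^s(B)$ is the locus where $\cE$ is an Azumaya algebra of degree $|\Gamma|$.
\end{lemma}

\begin{proof}
Let $\Spec F$ be the preimage of an affine neighbourhood of $y$. Let $I\subset F$ and $\mathfrak m\subset F^G$ be the ideals of $O$ and $y$, and let $N$ be a finite-dimensional $G$-module. As $G$ is reductive, $\bigoplus_k(I^k\otimes N)^G$ is a finitely generated module over the finitely generated algebra $\bigoplus_k(I^k)^G$. The generators of positive degree of this algebra lie in $\mathfrak m$. So, for every $j$, we have $(I^k\otimes N)^G\subset\mathfrak m^j(F\otimes N)^G$ for large $k$. Since $\mathfrak m\subset I$, the two filtrations define the same topology. This gives the formulas.

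It also shows that the surjection from $\widehat\cE_y$ onto $(\C[O]\otimes\End(M_0))^G$ has a topologically nilpotent kernel. If the polystable module is $\bigoplus S_i^{m_i}$, the target is the commutant $\prod\End(S_i)$ of its automorphism group. This gives the simple modules. In particular, $\cE$ can be Azumaya of degree $|\Gamma|$ only at stable points, and it is so there by Theorem \ref{king}(1).
\end{proof}

\begin{definition}\label{mainpart}
Let $\iota$ be the inclusion of $\cM_\theta^s(B)$. The \emph{main part} of $\cM_\theta(B)$ is the pair $(Y,\cA)$, where $Y$ is the scheme-theoretic closure of $\cM_\theta^s(B)$ and $\cA$ is the image of $\cE\to\iota_*\iota^*\cE$.
\end{definition}

Azumaya loci and scheme-theoretic closures commute with flat base change. Hence the completion of $(Y,\cA)$ at $y$ is determined by the pair $(\widehat\cO_y,\widehat\cE_y)$.

\section{Symplectic reflection algebras}

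From now on, $(U,\omega)$ is a symplectic vector space of dimension $2n$ and $\Gamma$ is a finite subgroup of $\mathrm{Sp}(U)$. We set
$$\Pi:=S(U)\rtimes\Gamma,\qquad R:=S(U)^\Gamma,\qquad X:=\Spec R\cong U/\Gamma.$$
An element $s\in\Gamma$ is a \emph{symplectic reflection} if $1-s$ has rank $2$. We then write $\omega_s$ for the form which equals $\omega$ on $(1-s)U$ and has kernel $U^s$. A \emph{parameter} is a conjugation-invariant function $c$ on the symplectic reflections. We put $\gamma_c:=\sum_sc_ss$ and $\theta_c(N):=\tr_N(\gamma_c)$, so that $\theta_c(M_0)=0$. We call $c$ \emph{integral} if $\theta_c$ takes integer values. In this case $\gamma_c$ is self-adjoint, that is, $c_{s^{-1}}=\overline{c_s}$.

\begin{definition}
The algebra $H_c$ is the quotient of $T(U)\rtimes\Gamma$ by the relations
$$[u,u']=\sum_sc_s\,\omega_s(u,u')\,s\qquad(u,u'\in U).$$
Its centre is denoted by $Z_c$. The \emph{Calogero--Moser space} is $\cZ_c:=\Spec Z_c$.
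\end{definition}

Thus $H_0=\Pi$ and $\cZ_0=X$. Let $\mathbf e$ be the idempotent of the trivial character of $\Gamma$. We use the following facts (\cite[Theorems 1.3, 1.5, 1.7, 3.1, Lemma 3.5]{EG} and \cite[\S7]{BG}).

\begin{theorem}\label{EG}
For the filtration by degree in $U$, we have $\mathrm{gr}\,H_c=\Pi$; so $H_c$ is noetherian of finite global dimension. The variety $\cZ_c$ is irreducible, normal and Gorenstein, of dimension $2n$. The $Z_c$-modules $H_c$ and $H_c\mathbf e$ are finitely generated and maximal Cohen--Macaulay, and $H_c=\End_{Z_c}(H_c\mathbf e)$. A simple module has dimension $|\Gamma|$ if and only if its central character lies in the smooth locus $\cZ_c^{sm}$. On $\cZ_c^{sm}$, the module $H_c\mathbf e$ is locally free and its fibres afford the regular representation.
\end{theorem}

\begin{example}\label{ex1}
{\small Let $\Gamma$ be the group of $e$-th roots of unity and $U=\C x\oplus\C x^\vee$, where $\omega(x^\vee,x)=1$ and $s$ acts on $x^\vee$ by $s$ and on $x$ by $s^{-1}$. Let $\varepsilon_j$ be the idempotent of the character $s\mapsto s^j$. Integers $(n_j)_{j\in\Z/e}$ define an integral parameter by $\gamma_c=e\sum_j(n_j-n_{j-1})\varepsilon_j$. The relation of $H_c$ is $[x^\vee,x]=\gamma_c$.}
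\end{example}

\begin{proposition}\label{CM}
The main part of $\cM_0(H_c)$ is $(\cZ_c,H_c)$, and its stable locus is $\cZ_c^{sm}$. The constituents of the semisimple module attached to $z\in\cZ_c$ are exactly the simple $H_c$-modules with central character $z$.
\end{proposition}

\begin{proof}
Consider a family of simple modules in $\Rep(H_c)$ over a commutative ring $F$. By the theorems of Burnside and Nakayama, $F\otimes H_c$ maps onto $F\otimes\End(M_0)$. So $Z_c$ acts by scalars, and we get a morphism $\Spec F\to\cZ_c^{sm}$. By Theorem \ref{EG}, the family is locally the pull-back of $H_c\mathbf e$. Hence the stable locus is $\cZ_c^{sm}$, and $\cE$ restricts to $H_c$ on it.

The sections of $\cO$ and of $H_c$ over $\cZ_c^{sm}$ are $Z_c$ and $H_c$, because both modules are reflexive. They all extend to $\cM_0(H_c)$: for $H_c$ use the tautological homomorphism, and for $Z_c$ use $|\Gamma|^{-1}\tr$. As $\cM_0(H_c)$ is affine, the first assertion follows.

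The closed orbit above $z$ lies in the closure of the set of simple modules, so $Z_c$ acts on it by the character $z$. Conversely, a simple $H_c$-module with central character $z$ is a simple $\widehat\cE_z$-module, and Lemma \ref{completion} applies.
\end{proof}

For two $\Gamma$-modules $N$ and $N'$, we set
$$K(N,N'):=\big(\textstyle\bigwedge U^*\otimes\Hom(N,N')\big)^\Gamma,\qquad K(N):=K(N,N).$$
These graded spaces are multiplied by exterior product and composition, and brackets between their elements are graded commutators. An element $\xi\in K^1(N)$ is an equivariant map $U\to\End(N)$, and $\xi^2(u,u')=[\xi(u),\xi(u')]$. So $\xi$ defines an $H_c$-module if and only if
$$\xi^2=\kappa_c,\qquad\text{where }\kappa_c:=\sum_sc_s\,\omega_s\otimes s.$$

\begin{lemma}\label{koszul}
We have $\kappa_cb=b\kappa_c$ for all $b\in K(N,N')$. If $(N,\xi)$ and $(N',\xi')$ are $H_c$-modules, then $b\mapsto\xi'b-(-1)^{\deg b}b\xi$ is a differential on $K(N,N')$, with cohomology $\Ext^\bullet_{H_c}(N,N')$.
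\end{lemma}

\begin{proof}
The form $\omega_s$ spans $\bigwedge^2((1-s)U^*)$, so $\omega_s\wedge s^{-1}\alpha=\omega_s\wedge\alpha$ for all $\alpha\in\bigwedge U^*$. As $b$ is invariant, it follows that $\omega_s\otimes s$ commutes with $b$. Hence the given map has square zero.

The functor $K^m(N,-)$ is represented by the projective module $H_c\otimes_{\C\Gamma}(\bigwedge^mU\otimes N)$. These modules therefore form a complex, which is augmented over $N$. Its associated graded complex is the Koszul resolution $S(U)\otimes\bigwedge^\bullet U\otimes N$. So it is a projective resolution of $N$.
\end{proof}

\section{Rotation}

Since $\Gamma$ lies in a compact symplectic group, we may assume that $(\omega_{ij}):=(\omega(e_i,e_j))$ is the standard symplectic matrix. The antilinear map $J$ given by $Je_j=\sum_i\omega_{ij}e_i$ commutes with $\Gamma$ and satisfies $J^2=-1$. Let $N$ be a finite-dimensional unitary $\Gamma$-module. For $\alpha\in K^1(N)$ and $\beta\in K^2(N)$, we define
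$$\bar\alpha(u):=\alpha(Ju)^*,\qquad\bar\beta(u,u'):=\beta(Ju,Ju')^*,\qquad\beta^\omega:=\tfrac12\sum_{i,j}\omega_{ij}\beta_{ij},$$
where $\beta_{ij}=\beta(e_i,e_j)$. For $\alpha,\alpha'\in K^1(N)$ and $c$ integral, the definitions give
\begin{equation}\label{bar}
\bar{\bar\alpha}=-\alpha,\quad\overline{[\alpha,\alpha']}=-[\bar\alpha,\bar\alpha'],\quad[\alpha,\bar\alpha]^\omega=\mu(\alpha),\quad\bar\kappa_c=\kappa_c,\quad\kappa_c^\omega=\gamma_c.
\end{equation}
The last two formulas use the fact that the plane $(1-s)U$ is stable under $J$.

The next result says that the single equation $\mu(\xi)=\gamma_c$ forces a whole family of commutation relations.

\begin{proposition}\label{trace}
Let $c$ and $c'$ be integral parameters. If $\xi\in K^1(M_0)$ satisfies $\xi^2=\kappa_{c'}$ and $\mu(\xi)=\gamma_c$, then $[\xi,\bar\xi]=\kappa_c$.
\end{proposition}

\begin{proof}
For every $\zeta\in K^1(M_0)$ and every parameter $d$, we claim that
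\begin{equation}\label{chern}
\tr\big((\zeta^2-\kappa_d)^2\big)=0\quad\text{in }\textstyle\bigwedge^4U^*.
\end{equation}
Moving one factor $\zeta$ around the trace changes the sign. So $\tr(\zeta^4)=0$, and also $\tr(\kappa_d\zeta^2)=0$ because $\kappa_d$ is central. Moreover,
$$\tr(\kappa_d^2)=\sum_{s,s'}d_sd_{s'}\tr_{M_0}(ss')\,\omega_s\wedge\omega_{s'}.$$
Only the terms with $s'=s^{-1}$ can contribute, and for them $\omega_s\wedge\omega_{s'}=\omega_s\wedge\omega_s=0$. This proves the claim.

Set $\beta:=[\xi,\bar\xi]-\kappa_c$. By (\ref{bar}), we have $\bar\beta=\beta$ and $\beta^\omega=0$. Apply (\ref{chern}) with $\zeta=\xi+\lambda\bar\xi$ and $d=c'+\lambda c$, for $\lambda\in\C$. Then $\zeta^2-\kappa_d=\lambda\beta+\lambda^2\bar\xi^2$, and the coefficient of $\lambda^2$ gives $\tr(\beta^2)=0$. Expanding the exterior product, we find
$$\tfrac18\sum\omega_{ij}\omega_{kl}\,(\beta^2)_{ijkl}=(\beta^\omega)^2-\tfrac12\sum\omega_{ij}\omega_{kl}\,\beta_{ik}\beta_{jl}.$$
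The equality $\bar\beta=\beta$ means that $\sum_{i,k}\omega_{ij}\omega_{kl}\beta_{ik}=\beta_{jl}^*$. Taking traces, we get $\sum_{j,l}\tr(\beta_{jl}^*\beta_{jl})=0$. Hence $\beta=0$.
\end{proof}

We now fix an integral parameter $c$ and write $\theta:=\theta_c$.

\begin{corollary}\label{homeo}
The map $\xi\mapsto\xi+\bar\xi$ is a homeomorphism from
$$\{\xi\in K^1(M_0)\mid\xi^2=0,\ \mu(\xi)=\gamma_c\}\quad\text{onto}\quad\{\zeta\in K^1(M_0)\mid\zeta^2=\kappa_c,\ \mu(\zeta)=0\}.$$
It induces a homeomorphism $h:\cM_\theta(\Pi)\to\cM_0(H_c)$.
\end{corollary}

\begin{proof}
If $\xi$ lies in the first set, then $\bar\xi^2=0$ and $[\xi,\bar\xi]=\kappa_c$. So $\zeta=\xi+\bar\xi$ satisfies $\zeta^2=\kappa_c$ and $[\zeta,\bar\zeta]=0$, whence $\mu(\zeta)=0$.

If $\zeta$ lies in the second set, then $\bar\zeta^2=-\kappa_c$, and Proposition \ref{trace} gives $[\zeta,\bar\zeta]=0$. So $\xi=(\zeta-\bar\zeta)/2$ satisfies $\xi^2=0$ and $[\xi,\bar\xi]=\kappa_c$.

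The two maps are mutually inverse and commute with the unitary subgroup of $G$. We conclude by Theorem \ref{king}(3).
\end{proof}

\begin{example}\label{ex2}
{\small In Example \ref{ex1}, let $(v_j)$ be an orthonormal basis of $M_0$ with $\varepsilon_jv_j=v_j$. Write $\xi(x)v_j=p_jv_{j-1}$ and $\xi(x^\vee)v_{j-1}=r_jv_j$. The equation $\xi^2=0$ says that $p_jr_j$ is independent of $j$. The equation $\mu(\xi)=\gamma_c$ says that $|r_{j+1}|^2-|p_{j+1}|^2+en_j$ is independent of $j$.}
\end{example}

\begin{proposition}\label{kahler}
Let $N$ be a finite-dimensional unitary $\Gam$-module and let $\xi\in K^1(N)$ satisfy $\xi^2=0$ and $[\xi,\bar\xi]=\kappa_c$. On $K:=K(N)$, set $D:=[\xi,-]$ and $\bar D:=[\bar\xi,-]$, and let $C:=\ker\bar D$. Then the inclusions
$$(K,D)\longleftarrow(C,D)\longrightarrow(K,D+\bar D)$$
are quasi-isomorphisms of differential graded algebras. If $(N,\xi)$ is an orthogonal direct sum, they respect the corresponding blocks of $K$.
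\end{proposition}

\begin{proof}
By Lemma \ref{koszul}, the derivations $D$ and $\bar D$ satisfy $D^2=\bar D^2=[D,\bar D]=0$. We give $\End(N)$ the Hermitian form $\tr(bb'^*)$. Let $\epsilon_i$ be the exterior multiplications by the dual basis of $(e_i)$, and $\iota_i$ their adjoints. Then
$$D=\sum_i\epsilon_i\otimes\ad\xi_i,\qquad D^*=\sum_i\iota_i\otimes\ad\xi_i^*.$$
Let $\Omega$ be the multiplication by $\omega$. From $[\iota_i,\Omega]=\sum_j\omega_{ij}\epsilon_j$ we obtain the K\"ahler identities
$$[D^*,\Omega]=\bar D,\qquad[\bar D^*,\Omega]=-D.$$
The first one and $(D^*)^2=0$ give $[D^*,\bar D]=0$. Both together, with $[D^*,\bar D^*]=0$, give $[D,D^*]=[\bar D,\bar D^*]=:\Delta$.

Hence $D$ and $\bar D$ commute with $\Delta$ and vanish on $\ker\Delta$. On $(\ker\Delta)^\perp$, the operator $\eta:=D^*\Delta^{-1}$ satisfies $[D,\eta]=1$ and $[\bar D,\eta]=0$. It therefore preserves $C\cap(\ker\Delta)^\perp$, and it is a contracting homotopy for both $D$ and $D+\bar D$. So the three complexes all have cohomology $\ker\Delta$. All these operators preserve the blocks.
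\end{proof}

\section{Local structure}

Let $y$ be a closed point of $\cM_\theta(\Pi)$ and $z:=h(y)$. Choose a representative $\xi$ of $y$ as in Corollary \ref{homeo}. We obtain a polystable $\Pi$-module $M:=(M_0,\xi)$ and a semisimple $H_c$-module $M':=(M_0,\xi+\bar\xi)$. By Proposition \ref{kahler} in degree $0$, they have the same endomorphisms. So we can write
$$M=\bigoplus_iS_i^{m_i},\qquad M'=\bigoplus_iL_i^{m_i},$$
where the $S_i$ are distinct stable modules, the $L_i$ are distinct simple modules, and $S_i=L_i$ as $\Gamma$-modules. In particular, $h$ matches the stable loci.

Let $\cC$ (resp.\ $\cC'$) be the abelian category of iterated extensions of the $S_i$ (resp.\ of the $L_i$). Let $\mathfrak a$ be the annihilator of $M'$ and $\widehat H:=\varprojlim H_c/\mathfrak a^k$. Then $\cC'$ is the category of finite-dimensional continuous $\widehat H$-modules.

\begin{proposition}\label{phi}
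There is a homomorphism $\varphi:\Pi\to\widehat H$, equal to the identity on $\C\Gamma$, such that the restriction functor $\varphi^*$ is an equivalence $\cC'\to\cC$ with $\varphi^*L_i\cong S_i$. For all $m$, there are isomorphisms
$$\Ext^m_{H_c}(N,N')\cong\Ext^m_\Pi(\varphi^*N,\varphi^*N'),$$
natural in $N,N'\in\cC'$.
\end{proposition}

\begin{proof}
Choose for each $i$ a projection of $M$ onto a summand $S_i$. These idempotents lie in $C$. They cut out of the three algebras of Proposition \ref{kahler} three quasi-equivalent differential graded categories, with objects indexed by $i$. Quasi-equivalences extend to one-sided twisted complexes \cite{BoKa}, and the resulting triangulated equivalences match the iterated extensions of the given objects.

For $(K,D)$, such an iterated extension is a direct sum of modules $S_i$ together with a strictly triangular element $b$ of degree $1$ such that $Db+b^2=0$. This equation says that $(\xi+b)^2=0$, so it defines an object of $\cC$. Every object of $\cC$ arises in this way, since extensions split over $\C\Gamma$. The morphism complexes are those of Lemma \ref{koszul}. The same holds for $(K,D+\bar D)$ and $\cC'$. We thus get an equivalence $E:\cC'\to\cC$ which takes $L_i$ to $S_i$, together with natural isomorphisms on all $\Ext$ groups.

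Put $H^{(k)}:=H_c/\mathfrak a^k$ and $Q_k:=E(H^{(k)})$, a $(\Pi,H^{(k)})$-bimodule. The functor $E$ is exact. So it equals $Q_k\otimes_{H^{(k)}}-$ on $H^{(k)}$-modules, and $Q_k$ is projective over $H^{(k)}$. As $\C\Gamma$ is semisimple, $Q_k$ is also projective as a $(\C\Gamma,H^{(k)})$-bimodule. Now $Q_1=\bigoplus S_i\otimes L_i^*$ is isomorphic to $H^{(1)}$ as a $(\C\Gamma,H^{(1)})$-bimodule. By projectivity and Nakayama's lemma, this isomorphism lifts to compatible isomorphisms $Q_k\cong H^{(k)}$ of $(\C\Gamma,H^{(k)})$-bimodules. The left action of $\Pi$ then defines $\varphi$, and $E\cong\varphi^*$.
\end{proof}

\begin{proposition}\label{formal}
Let $\cE$ and $\cE'$ be the sheaves of section 1 on $\cM_\theta(\Pi)$ and $\cM_0(H_c)$. There are compatible isomorphisms $\widehat\cO_y\cong\widehat\cO_z$ and $\widehat\cE_y\cong\widehat\cE'_z$. They identify the tautological homomorphism of $\Pi$ with the composite $\Pi\xrightarrow{\varphi}\widehat H\to\widehat\cE'_z$.
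\end{proposition}

\begin{proof}
Let $O$ and $O'$ be the orbits of $M$ and $M'$. The ideal $\mathfrak a$ acts by zero on $O'$, so $\mathfrak a^k$ acts by zero on $O'_k$. Composition with $\varphi$ therefore gives $G$-equivariant morphisms $O'_k\to\Rep(\Pi)$. They map $O'$ isomorphically onto $O$, since $\varphi^*M'\cong M$ and the two modules have the same automorphisms. So we have a morphism from the formal neighbourhood of $O'$ to that of $O$.

Let $F$ be a local Artin $\C$-algebra. An $F$-point of $\Rep(H_c)$ centred at $M'$ is a deformation of $M'$ over $F$. It is an object of $\cC'$ with an action of $F$ and a reduction map to $M'$. The same is true for $\Pi$, $\varphi^*M'$ and $\cC$. The functor $\varphi^*$ is an equivalence and does not change the underlying $\Gamma$-modules, so it induces a bijection on these $F$-points. Hence our morphism is an isomorphism on completed local rings. As it is also an isomorphism $O'\to O$, it gives isomorphisms $O'_k\cong O_k$ for all $k$. We conclude by Lemma \ref{completion}.
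\end{proof}

\section{Crepant partial resolutions}

A \emph{projective crepant partial resolution} of $X$ is a projective birational morphism $f:Y\to X$ with $Y$ normal and $K_Y=f^*K_X$. The $\Q$-factorial terminalizations are examples. For an integral parameter $c$, we denote by $(Y_c,\cA_c)$ the main part of $\cM_{\theta_c}(\Pi)$. In this section we prove our main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a finite subgroup of $\mathrm{Sp}(U)$ and $c$ an integral parameter.
\begin{enumerate}
\item The map $h$ is a homeomorphism $Y_c\to\cZ_c$. At corresponding points, the completion of $(Y_c,\cA_c)$ is isomorphic to that of $(\cZ_c,H_c)$. In particular, $\mathcal P_c:=\cA_c\mathbf e$ and $\cA_c=\mathcal{E}nd(\mathcal P_c)$ are maximal Cohen--Macaulay, and $\cA_c$ has locally finite global dimension.
\item We have $H^0(Y_c,\cA_c)=\Pi$ and $H^i(Y_c,\cA_c)=0$ for $i>0$. The derived functor of global sections is an equivalence
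$$D^b(\mathrm{coh}\,\cA_c)\xrightarrow{\ \sim\ }D^b(\Pi\text{-}\mathrm{mod}).$$
\item The scheme $Y_c$ is a projective crepant partial resolution of $X$.
\item Every projective crepant partial resolution of $X$ is isomorphic over $X$ to $Y_c$ for some integral $c$.
\end{enumerate}
\end{theorem}

Thus every minimal model of $X$ has a noncommutative crepant resolution which is derived equivalent to $\Pi$. When the minimal model is smooth, $\mathcal P_c$ is a vector bundle, and we recover the theorem of \cite{BeKa} without reduction to positive characteristic.

In sections 5.1 to 5.3, we write $(Y,\cA)$ for $(Y_c,\cA_c)$.

\subsection{The variety $Y_c$}

The homeomorphism $h$ matches the stable loci, hence also their closures. By Proposition \ref{CM}, it maps $Y$ onto $\cZ_c$. Proposition \ref{formal} and the remark after Definition \ref{mainpart} identify the completions, compatibly with $\C\Gamma$. Together with Theorem \ref{EG}, this proves (1).

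In particular, $Y$ is normal, Gorenstein and connected, hence irreducible. By Proposition \ref{CM}, for $z\in\cZ_c$ the algebra $\widehat H$ is the completion of $H_c$ at $z$. So
\begin{equation}\label{local}
\widehat\cA_y\cong\widehat H,\quad\text{and the map }\Pi\to\widehat\cA_y\text{ is }\varphi.
\end{equation}

Proposition \ref{CM} for $c=0$ shows that $X$ is a closed subscheme of $\cM_0(\Pi)$, and that $X^{sm}$ is the open set of simple modules. Simple modules are stable, so $\cM_\theta(\Pi)\to\cM_0(\Pi)$ is an isomorphism over $X^{sm}$. Thus $Y$ is the closure of $X^{sm}$. We obtain a projective morphism $f:Y\to X$ which is an isomorphism over $X^{sm}$. The map $\Pi\to H^0(\cA)$ is $R$-linear, because this holds over $X^{sm}$ and $\cA$ is torsion-free.

\subsection{The derived equivalence}

Let $\Psi:D^b(\mathrm{coh}\,\cA)\to D^b(\Pi\text{-}\mathrm{mod})$ be the derived functor of global sections. Its left adjoint is $\Phi:=\cA\otimes^L_\Pi-$. It preserves boundedness because $\Pi$ has finite global dimension.

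\medskip\noindent
\textbf{Step 1:} \emph{For simple $\cA$-modules $S$ and $S'$, the map $\Ext^\bullet_\cA(S,S')\to\Ext^\bullet_\Pi(\Psi S,\Psi S')$ is bijective.}

Suppose first that $S$ and $S'$ are supported at distinct points. The left side is zero. The $\Pi$-modules $\Psi S$ and $\Psi S'$ are summands of two polystable modules. Apply Proposition \ref{kahler} to the direct sum of the latter. It identifies the $\Ext$ groups between them with those between two $H_c$-modules with distinct central characters. So the right side is zero too.

Suppose now that both are supported at $y$. By (\ref{local}), the $\cA$-modules of finite length at $y$ form the category $\cC'$, their $\Ext$ groups are those over $H_c$, and $\Psi=\varphi^*$ on them. For fixed $N\in\cC'$, we have a morphism of $\delta$-functors on $\cC'$
$$\Ext^\bullet_{H_c}(N,-)\longrightarrow\Ext^\bullet_\Pi(\varphi^*N,\varphi^*-),$$
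which is bijective in degree $0$. By the Artin--Rees lemma, the injective hull of an object of $\cC'$ is a union of objects of $\cC'$. So the first $\delta$-functor is effaceable in positive degrees. By the natural isomorphisms of Proposition \ref{phi}, so is the second. Both are then universal, and the morphism is an isomorphism.

\medskip\noindent
\textbf{Step 2:} \emph{The counit $\Phi\Psi\to\mathrm{id}$ is an isomorphism.}

By Step 1, the cone of $\Phi\Psi S\to S$ has no nonzero morphism to any shift of a simple module. So it is zero for every simple $S$.

Take the Koszul resolution $\Pi\otimes_{\C\Gamma}(\bigwedge^\bullet U\otimes\Pi)$ of the bimodule $\Pi$, and extend scalars to $\cA$ on both sides. We get a bounded complex of coherent bimodules on $Y\times Y$, which maps to the diagonal bimodule $\cA$. Let $\mathcal K$ be the cone of this map. The cone of the counit at an object $N$ is the integral transform of $N$ with kernel $\mathcal K$.

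Suppose that $\mathcal K$ is not exact, and let $\mathcal F$ be its top nonzero cohomology sheaf. By Nakayama's lemma, $\mathcal F\otimes_\cA S\neq0$ for some simple module $S$, supported at a point $y$. This sheaf is the top cohomology of $\mathcal K\otimes^L_\cA S$, and it lives on $Y\times\{y\}$. So the transform of $S$ is nonzero, a contradiction. Hence $\mathcal K$ is exact.

\medskip\noindent
\textbf{Step 3:} \emph{The unit $\mathrm{id}\to\Psi\Phi$ is an isomorphism.}

We follow \cite{BKR}. Complete the unit at $\Pi$ to a triangle $Q\to\Pi\to\Psi\cA\to Q[1]$. By Step 2 we have $\Phi Q=0$, so $\RHom_\Pi(Q,\Psi N)=0$ for all $N$.

Let $P$ be the Koszul complex on generators of a maximal ideal of $R$. The complex $\Psi(P\otimes_R\cA)=P\otimes_R\Psi\cA$ has finite-dimensional cohomology. As $\Gamma\subset\mathrm{SL}(U)$, Serre duality for $\Pi$ gives
$$\RHom_\Pi(P\otimes_R\Psi\cA,Q)^*\cong\RHom_\Pi(Q,\Psi(P\otimes_R\cA))[2n]=0.$$
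This holds for every maximal ideal, so $\RHom_\Pi(\Psi\cA,Q)=0$ by Nakayama's lemma.

Hence $\Pi\cong Q\oplus\Psi\cA$, with no morphisms between the two summands. The projection onto $Q$ is then a central idempotent of $\Pi$. The centre $R$ of $\Pi$ is a domain and $\Psi\cA\neq0$, so $Q=0$. Thus $\Psi\cA=\Pi$. Since $\Pi$ generates the derived category, the unit is an isomorphism. This proves (2).

\subsection{Crepancy}

The variety $X$ has canonical singularities. So a generator of the trivial sheaf $\omega_X$ pulls back to a section $\sigma$ of the line bundle $\omega_Y$. The sheaf $\cA$ is maximal Cohen--Macaulay, and it is Azumaya outside a set of codimension at least $2$. The trace form therefore identifies it with its dual, and $R\mathcal{H}om(\cA,\omega_Y)\cong\cA\otimes\omega_Y$. By Grothendieck duality and (2),
$$\Psi(\cA\otimes\omega_Y)\cong\RHom_R(\Pi,\omega_X)=\Hom_R(\Pi,\omega_X).$$
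So $\Psi$ takes $\sigma:\cA\to\cA\otimes\omega_Y$ to a map between reflexive $R$-modules. This map is bijective over $X^{sm}$, hence bijective. By (2), $\sigma$ is itself an isomorphism, so it vanishes nowhere. This proves (3).

\subsection{All partial resolutions occur}

Let $X^\circ\subset X$ be the image of the set of points $p$ whose stabilizer $\Gamma_p$ is trivial or has a fixed space of codimension $2$. In the second case, $\Gamma_p$ is a subgroup of $\mathrm{SL}_2(\C)$. Let $\widetilde X\to X^\circ$ be the restriction of the $\Gamma$-Hilbert scheme. \'Etale locally, it is the product of an affine space and the minimal resolution of $\C^2/\Gamma_p$, and its tautological family is induced from $\Gamma_p$. We use two known facts.
\begin{itemize}
\item The exceptional curves $C_{p,\rho}$ above $p$ are indexed by the nontrivial $\rho\in\Irr(\Gamma_p)$. The determinant of the tautological bundle attached to $\rho'$ has degree $\delta_{\rho\rho'}$ on $C_{p,\rho}$ \cite{GV,IN}.
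\item The crepant divisorial valuations $v$ over $X$ are those of the exceptional divisors $E_v$ of $\widetilde X$. Indeed, their centres are images of fixed spaces of elements of age one \cite{IR}, and in $\mathrm{Sp}(U)$ these elements are the symplectic reflections.
\end{itemize}

Let $Y'$ be a projective crepant partial resolution, with an ample line bundle $\cL$. The class group of $X$ is finite. So, after taking a power, $\cL=\cO(-E)$ for an exceptional Cartier divisor $E$. Put $m_v:=v(E)$. Every exceptional prime divisor of $Y'$ is crepant, so
\begin{equation}\label{proj}
H^0(Y',\cL^k)=\{r\in R\mid v(r)\geq km_v\text{ for all crepant }v\}.
\end{equation}
Hence $Y'$ is determined, over $X$, by the vector $(m_v)$ up to a positive scalar.

Let $\widetilde E:=-\sum_vm_vE_v$ and $d_{p,\rho}:=\widetilde E\cdot C_{p,\rho}$. For large $k$, the bundle $\cL^k$ is globally generated. So for each $v$, some section (\ref{proj}) of $\cO(k\widetilde E)$ does not vanish identically on $E_v$. The deformations of $C_{p,\rho}$ sweep out one of the $E_v$, and it follows that $d_{p,\rho}\geq0$.

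There is a unique class function $c$ on $\Gamma_p\setminus\{1\}$ such that
$$|\Gamma:\Gamma_p|\sum_{s\neq1}c_s\,\rho(s)=d_{p,\rho}\quad\text{for all nontrivial }\rho\in\Irr(\Gamma_p).$$
It depends only on $\Gamma_p$, compatibly with conjugation. Each symplectic reflection lies in exactly one of the subgroups $\Gamma_p$, so we have defined a parameter $c$. It satisfies $\theta_c(\Ind_{\Gamma_p}^\Gamma\rho)=d_{p,\rho}$. The function $\theta_c$ takes rational values, so we may assume that $c$ is integral after replacing $\cL$ by a power.

The module attached to a point of $\widetilde X$ above $p$ is induced from a quotient of a polynomial ring which affords the regular representation of $\Gamma_p$. Its proper submodules are induced from proper ideals of this quotient, and these do not contain the trivial character. As $d_{p,\rho}\geq0$, the module is $\theta_c$-semistable. We obtain a morphism $\widetilde X\to Y_c$ over $X$. By Theorem \ref{king}(2), the pull-back of $\cL_{\theta_c}$ has degree $d_{p,\rho}$ on $C_{p,\rho}$.

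The intersection matrices of the curves $C_{p,\rho}$ are negative definite, so these degrees determine an exceptional divisor on $\widetilde X$. Hence the vector attached to $(Y_c,\cL_{\theta_c})$ is a positive multiple of $(m_v)$. By (3) and (\ref{proj}), we have $Y'\cong Y_c$. This completes the proof of Theorem \ref{main}.\hfill$\square$

\section{Families and the functions $a$ and $A$}

Let $W\subset\mathrm{GL}(V)$ be a complex reflection group. We take $\Gamma=W$ and $U=V^*\oplus V$, with dual orthonormal bases $(x_i)$ and $(x_i^\vee)$ such that $\omega(x_i^\vee,x_j)=\delta_{ij}$. For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer and $e_H$ the order of $W_H$. Let $\varepsilon_{H,j}\in\C W_H$ be the idempotent of the character $\det^j$.

Consider a cyclotomic specialization $u_{H,j}\mapsto\exp(2\pi ij/e_H)\,q^{n_{H,j}}$ of the generic Hecke algebra, where the integers $n_{H,j}$ depend only on the orbit of $H$. Let $a_\chi$ and $A_\chi$ be the valuation and the degree in $q$ of the Schur element of $\chi\in\Irr(W)$. They are taken with respect to the canonical trace, which exists for all $W$ \cite{CCPP}. If $m^\chi_{H,j}$ is the multiplicity of $\det^j$ in $\chi|_{W_H}$, then by \cite{BMM}
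\begin{equation}\label{aA}
a_\chi+A_\chi=\sum_{H,j}n_{H,j}\Big(\frac{e_H\,m^\chi_{H,j}}{\chi(1)}-1\Big).
\end{equation}
To this specialization we attach the integral parameter $c$ given by
$$\sum_{s\in W_H\setminus\{1\}}c_ss=e_H\sum_j(n_{H,j}-n_{H,j-1})\,\varepsilon_{H,j}.$$
The defining relations show that the following element is central in $H_c$:
$$\mathbf{eu}:=\sum_ix_ix_i^\vee+\sum_{H,j}e_H\,n_{H,j}\,\varepsilon_{H,j}.$$

The torus $T=(\C^\times)^2$ scales $V^*$ and $V$, and so acts on $Y_c$. Its subtorus $T_0=\{(\tau,\tau^{-1})\}$ acts on $\cZ_c$. Each $\chi$ defines a simple graded $H_c$-module $L(\chi)$, whose part of lowest degree affords $\chi$ and is killed by $V$. Let $z_\chi$ be its central character. The $z_\chi$ are exactly the $T_0$-fixed points of $\cZ_c$, and the fibres of $\chi\mapsto z_\chi$ are the \emph{Calogero--Moser families} \cite{Go1}. Their comparison with the Rouquier blocks was begun in \cite{GM}.

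Set $y_\chi:=h^{-1}(z_\chi)$, and let $\xi$ represent $y_\chi$ as in Corollary \ref{homeo}. With $\|b\|^2=\tr(bb^*)$, we define
$$\mathbf a_\chi:=-\frac1{|W|}\sum_i\|\xi(x_i)\|^2,\qquad\mathbf A_\chi:=\frac1{|W|}\sum_i\|\xi(x_i^\vee)\|^2.$$

\begin{theorem}\label{families}
Let $W$ be a complex reflection group and $c$ the parameter of a cyclotomic specialization.
\begin{enumerate}
\item The map $\chi\mapsto y_\chi$ induces a bijection between the Calogero--Moser families and the $T$-fixed points of $Y_c$.
\item The torus $T$ acts on the fibre of $\cL_{\theta_c}$ at $y_\chi$ with weight $|W|\cdot(-\mathbf a_\chi,\mathbf A_\chi)$. In particular, $\mathbf a$ and $\mathbf A$ are constant on these families.
\item For all $\chi\in\Irr(W)$, we have $\mathbf a_\chi+\mathbf A_\chi=a_\chi+A_\chi$.
\end{enumerate}
\end{theorem}

\begin{proof}
The unit circle of $T_0$ commutes with $J$, so $h$ is equivariant for it. Hence the $y_\chi$ are the $T_0$-fixed points of $Y_c$. They form a finite $T$-stable set, so $T$ fixes each of them. This proves (1).

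The compact torus of $T$ preserves the equations of Corollary \ref{homeo} and the unitary orbit of $\xi$. Differentiating, we find self-adjoint elements $\delta_1,\delta_2\in\End_W(M_0)$ such that, for all $i$,
$$[\delta_1,\xi(x_i)]=\xi(x_i),\qquad[\delta_2,\xi(x_i^\vee)]=\xi(x_i^\vee),\qquad[\delta_1,\xi(x_i^\vee)]=[\delta_2,\xi(x_i)]=0.$$
By Theorem \ref{king}(2), the weight of $\cL_{\theta_c}$ is $(\tr(\gamma_c\delta_1),\tr(\gamma_c\delta_2))$. Since $\gamma_c=\mu(\xi)$, we have $\tr(\gamma_c\delta_k)=\sum_i\tr(\xi_i^*[\delta_k,\xi_i])$. This gives (2).

Let $\zeta=\xi+\bar\xi$. Then $\zeta(x_i)=\xi(x_i)+\xi(x_i^\vee)^*$ and $\zeta(x_i^\vee)=\xi(x_i^\vee)-\xi(x_i)^*$. The product $\xi(x_i)\xi(x_i^\vee)$ equals its commutator with $\delta_1$, so its trace is zero. Therefore
$$\sum_i\tr\big(\zeta(x_i)\zeta(x_i^\vee)\big)=|W|\,(\mathbf a_\chi+\mathbf A_\chi).$$
So $\mathbf{eu}$ acts on $(M_0,\zeta)$ by the scalar $\mathbf a_\chi+\mathbf A_\chi+\sum_{H,j}n_{H,j}$. It acts on $L(\chi)$ by $\sum_{H,j}e_Hn_{H,j}m^\chi_{H,j}/\chi(1)$. The two scalars agree by Proposition \ref{CM}, and (3) follows from (\ref{aA}).
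\end{proof}

\begin{example}
{\small Let $W$ be cyclic of order $e$ and $\chi=\det^k$. In Example \ref{ex2}, a fixed point has $p_jr_j=0$. The number $|r_{j+1}|^2-|p_{j+1}|^2+en_j$ is the eigenvalue of $\mathbf{eu}$, namely $en_k$. Hence
$$\mathbf a_\chi=\sum_j\min(0,n_k-n_j),\qquad\mathbf A_\chi=\sum_j\max(0,n_k-n_j).$$
The Schur element of $\chi$ is $\prod_{j\neq k}(1-u_k/u_j)$, so here $\mathbf a=a$ and $\mathbf A=A$.}
\end{example}

In view of this example and of \cite{Go2}, we expect that $\mathbf a=a$ and $\mathbf A=A$ for every $W$. We have not proved this. By Theorem \ref{families}(3), either equality implies the other.

\end{document}
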